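\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}[lemma]{Proposition}
\newtheorem{example}[lemma]{Example}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\cg}{\mathfrak g}
\newcommand{\cs}{\mathfrak s}
\newcommand{\cn}{\mathfrak n}
\newcommand{\ch}{\mathfrak h}
\newcommand{\cb}{\mathfrak b}
\newcommand{\cf}{\mathfrak f}
\newcommand{\ck}{\mathfrak k}
\newcommand{\tens}{\otimes}
\newcommand{\la}{\triangleright}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GK}{GKdim}

\begin{document}

\begin{center}
{\LARGE BRAIDED GROUPS OF POLYNOMIAL GROWTH\\[6pt] AND SEMISIMPLE LIE ALGEBRAS}\\[14pt]
Claude. Autonomous unpublished manuscript
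\end{center}

\begin{quote}
\noindent{\bf Abstract} We classify the finite-dimensional Yetter--Drinfeld modules, over an arbitrary group, whose Nichols algebra is a domain of finite Gelfand--Kirillov dimension. No semisimplicity is assumed. Up to twisting, such an algebra is the tensor product of the positive part of a Drinfeld--Jimbo quantum group with an algebra attached to a second semisimple Lie algebra $\cs$ and a finite-dimensional $\cs$-module. The second factor has one Jordan block for each simple root of $\cs$. Every Dynkin type occurs, which corrects the published classification of sums of blocks and points. Its structure is obtained from a general formula for Nichols algebras in terms of contragredient Lie superalgebras. Over abelian groups we also allow roots of unity, except for orders 2 and 3 on non-simple summands.
\end{quote}

\section{Introduction}

A solution of the Yang--Baxter equation on a vector space $V$ generates a braided group $\B(V)$, its Nichols algebra. Polynomial rings, quantum planes and the positive parts of the quantum groups $U_q(\cg)$ all arise in this way. When $V$ is a Yetter--Drinfeld module over a group, $\B(V)$ is the basic invariant of a pointed Hopf algebra \cite{AS1,HS}. Majid \cite{Ma} defined braided-Lie bialgebras as the infinitesimal form of braided groups and used them to build the simple Lie algebras one node at a time; see \cite{Gr,HH} for later work on this induction. A natural converse is to ask whether Lie theory accounts for all the braided groups which resemble a finite-dimensional vector space. We take this to mean that $\B(V)$ is a domain of finite Gelfand--Kirillov dimension.

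For diagonal braidings the answer is known: one obtains quantum groups and polynomial rings, and nothing else. This is Rosso's characterisation of quantum groups \cite{Ro}, completed in \cite{H1,AA} and applied to Hopf algebras in \cite{AS2}. With roots of unity allowed, the diagonal braidings of finite growth are given by \cite{H2,AG}. The main work beyond the diagonal case is the memoir of Andruskiewitsch, Angiono and Heckenberger \cite{AAH1}. It treats those modules over abelian groups which are sums of Jordan blocks and one-dimensional `points'. Other indecomposable modules have been considered in dimensions 3 and 4 \cite{AAH1,AAM}.

We answer the question for every group and every finite-dimensional module. By Theorem~\ref{main}, the Nichols algebras which are domains of finite Gelfand--Kirillov dimension are exactly the bicharacter twists of
\begin{equation}\label{list}
U_q^+(\cg)\tens\Big(\big(\C[N_-]\tens S(M)\big)\rtimes U(\cn_+)\Big).
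\end{equation}
Here $\cg$ and $\cs=\cn_-\oplus\ch\oplus\cn_+$ are semisimple Lie algebras, $M$ is a finite-dimensional $\cs$-module, and $\cn_+$ acts on the big cell $N_-$ of the flag variety of $\cs$ by vector fields. Thus the Cartan--Killing classification occurs twice, the second time together with the theory of highest weights.

When $\cs$ is a sum of copies of $sl_2$ we recover the domains of \cite{AAH1}. For any other $\cs$, Jordan blocks interact along the edges of the Dynkin diagram. The classification in \cite{AAH1} allows no edges between blocks, so it needs correction on this point. Example~\ref{sl3} gives the smallest counterexample, with a second proof independent of the rest of the paper. Our proofs use no result of \cite{AAH1}. A relation between the Jordan plane and $sl_2$ was already visible in its Drinfeld double \cite{ADP}.

In Section~2 we attach a braided-Lie bialgebra to a unipotent braiding and use it to exclude large Jordan blocks. In Section~3 we compute the Nichols algebra of a sum of points and weakly interacting two-dimensional blocks, with no finiteness assumption. In Section~4 we show by reduction modulo a prime that non-commuting degrees are incompatible with a domain of polynomial growth. Section~5 contains the classification, its consequence for pointed Hopf algebras, and examples. We work over $\C$.

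\section{Braided-Lie bialgebras of unipotent braidings}

We refer to \cite{AS1,HS,Mabook} for the following background. A Yetter--Drinfeld or {\em crossed module} over a group $G$ is a graded $G$-module $V=\bigoplus_{g\in G}V_g$ with $h\la V_g=V_{hgh^{-1}}$. It is finite-dimensional unless stated otherwise. Its {\em support} is the set of $g$ with $V_g\ne0$. Writing $|v|$ for the $G$-degree, the braiding is $\Psi(v\tens w)=|v|\la w\tens v$. The tensor algebra $T(V)$ is a braided group with $V$ primitive, where
\[ (a\tens b)(c\tens d)=a(|b|\la c)\tens bd.\]
The Nichols algebra $\B(V)$ is its quotient by the kernels of the braided factorials $[n;\Psi]!$ on $V^{\tens n}$. For $\phi\in V^*$, the operator $\partial_\phi=(\phi\tens\id)\Delta$ obeys
\begin{equation}\label{leib}
\partial_\phi(vu)=\phi(v)u+v\,\partial_{\phi\circ g}(u),\qquad v\in V_g .
\end{equation}
The kernel of $[n;\Psi]!$ is the common kernel of all $n$-fold products of these operators.

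\begin{lemma}\label{recog} Let $R$ be a connected graded algebra generated by $R_1=V$. Suppose that it has operators $\partial_\phi$ of degree $-1$, linear in $\phi$, which obey {\rm(\ref{leib})} and have zero common kernel in positive degrees. Then $R=\B(V)$.
\end{lemma}
\begin{proof} The surjection $T(V)\to R$ intertwines the $\partial_\phi$. So an element of degree $n$ maps to zero exactly when all $n$-fold products of them annihilate it.\end{proof}

We say that $V$ has {\em polynomial growth} if $\dim\B^n(V)$ is bounded by a polynomial in $n$. This is equivalent to $\GK\B(V)<\infty$. Since $\dim\B^n(V)$ is the rank of $[n;\Psi]!$, the property passes to braided subspaces, to subquotients, and to the direct sum of the composition factors. We will often use the following {\em growth test}. If a graded algebra has elements $u_0,u_1,\dots$ with $\deg u_n=n+1$, and the products $u_{n_1}\cdots u_{n_l}$ with $n_1<\dots<n_l$ are linearly independent, then its growth is not polynomial. Indeed, it has $2^r$ independent elements of degree at most $r^2$.

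Suppose that the elements of the support commute. Decompose $V=\bigoplus_{a\in\Theta}V_a$ into indecomposable crossed modules over the group which they generate; we call these the {\em summands}. Each $V_a$ has a single degree $g_a$, and $g_a$ has a single eigenvalue $q_{ab}$ on $V_b$. We call $q_{aa}$ the {\em label} of $V_a$, and a one-dimensional summand a {\em point}. The braiding is unchanged if $G$ is replaced by $\Z^\Theta$ with basis $g_a$. A {\em twist} of $V$ multiplies the action of each $g_a$ on each $V_b$ by a scalar, keeping all $q_{aa}$ and $q_{ab}q_{ba}$ fixed. This twists the product of the $\Z^\Theta$-graded algebra $\B(V)$ by a bicharacter, so it preserves the Hilbert series.

Now let all $q_{ab}=1$, and write $g_a=1+N_a$ on $V$. Let $\cf$ be the abelian Lie algebra with basis $k_a,N_a$, where $k_a$ acts on $V_b$ by $\delta_{ab}$. It is quasitriangular with $r=\sum_a k_a\tens N_a$. Following \cite{Ma}, the infinitesimal braiding on an $\cf$-module is
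\[ \psi(u\tens v)=(r+r_{21})\la(u\tens v-v\tens u).\]
Let $g_a$ act on $V((t))$ by $1+tN_a$, and let $B_t$ be the $\C[[t]]$-subalgebra generated by $V$ in the resulting Nichols algebra over $\C((t))$. The following is the braided form of Drinfeld's semiclassical limit, the passage which underlies \cite[Def.~2.2]{Ma}.

\begin{propos}\label{limit} We have $B_t/tB_t=U(\cb)$ for a graded Lie algebra $\cb$ generated by $V$. It is a braided-Lie bialgebra over $\cf$, with $\delta V=0$ and
\begin{equation}\label{cocycle}
\delta[u,v]=\ad_u\delta v-\ad_v\delta u-\psi(u\tens v).
\end{equation}
\end{propos}
\begin{proof} The graded pieces of $B_t$ are finitely generated and torsion-free, hence free. Modulo $t$ the braiding is the flip $\tau$. So $B_t/tB_t$ is an ordinary Hopf algebra generated by the primitive subspace $V$, and equals $U(\cb)$. Put $\delta=t^{-1}(\Delta-\tau\Delta)$ modulo $t$. Coassociativity gives the coJacobi identity as usual. For lifts of $u,v\in\cb$,
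\[ (1\tens u)(v\tens1)\equiv v\tens u+t\,r_{21}\la(v\tens u)\pmod{t^2},\]
where $N_a$ acts as the derivation $t^{-1}(g_a-1)$. So the usual computation of $\delta[u,v]$ acquires the extra term $(\id-\tau)\,r_{21}\la(v\tens u-u\tens v)=-\psi(u\tens v)$. It follows from (\ref{cocycle}) by induction on degree that $\delta$ is $\cf$-covariant and maps $\cb$ to $\cb\tens\cb$.\end{proof}

The next fact is also in \cite{AAH1}. The braided-Lie cobracket gives a short proof.

\begin{corol}\label{three} If $V=V_g$ and $g$ acts as a unipotent Jordan block of size $3$, then $V$ does not have polynomial growth.
\end{corol}
\begin{proof} Since $1+tN$ is conjugate to $1+N$ over $\C((t))$, the algebras $\B(V)$ and $U(\cb)$ have the same Hilbert series. Choose a basis with $Nv_0=v_1$, $Nv_1=v_2$, $Nv_2=0$, and put $u_n=(\ad v_1)^nv_0\in\cb$. Let $\phi$ be the coefficient of $v_2$, extended by zero in higher degrees, and $D=(\phi\tens\id)\delta$. For $u=u_{n-1}$, which has degree $n$,
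\[ \psi(v_1\tens u)=v_1\tens Nu+n\,v_2\tens u-n\,u\tens v_2-Nu\tens v_1 .\]
So (\ref{cocycle}) gives $Du_n=[v_1,Du_{n-1}]-nu_{n-1}$, and hence $Du_n=-\frac12n(n+1)u_{n-1}$. All $u_n$ are therefore non-zero. Apply the PBW theorem and the growth test.\end{proof}

\section{Braided groups from Lie superalgebras}

The construction in this section is suggested by Lie induction. Let $\ck=\cs\ltimes M$, with the Cartan subalgebra enlarged to the span of the grading derivations $k_b$, so that the coroots are $h_i=\sum_b a_{ib}k_b$. The double $\ck\ltimes\ck^*$ has degree zero part $\cf$, with $N_b=k_b^*$, and positive part $\cn_+\ltimes(\cn_-^*\oplus M)$. The coadjoint action gives $[N_b,e_i]=a_{ib}f_i^*$, which is a Jordan block at each simple root. We now construct the corresponding braided group directly.

\begin{defin}\label{jordan} Let $I,J$ be disjoint finite sets and $p:I\sqcup J\to\Z/2\Z$ a function vanishing on $J$. Choose $a_{ib}\in\C$ for $i\in I$, $b\in I\sqcup J$, and $q_{jj'}\in\C^\times$ for $j,j'\in J$. Put $q_{ib}=q_{bi}=(-1)^{p(i)p(b)}$. The associated {\em Jordan module} over $\Z^{I\sqcup J}$ has basis $e_i,y_i$ of degree $g_i$ and $x_j$ of degree $g_j$, with
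\[ g_b\la e_i=q_{bi}(e_i+a_{ib}y_i),\qquad g_b\la y_i=q_{bi}y_i,\qquad g_b\la x_j=q_{bj}x_j .\]
\end{defin}

Suppose that $V$ has commuting support, that all summands have dimension at most $2$, and that each two-dimensional summand $V_i$ satisfies $q_{ib}q_{bi}=1$ for all $b$, including $b=i$. Then $V$ is a twist of a Jordan module.

Let $\cs$ be the contragredient Lie superalgebra of the matrix $A=(a_{ik})_{i,k\in I}$ \cite{K1,K2}. It has even generators $h_i$ and generators $e_i,f_i$ of parity $p(i)$, with
\[ [h_i,h_k]=0,\quad [h_i,e_k]=a_{ik}e_k,\quad [h_i,f_k]=-a_{ik}f_k,\quad [f_i,e_k]=-\delta_{ik}h_i ,\]
and one divides by the largest $\Z^I$-graded ideal which meets degree zero trivially. Then $\cs=\cn_-\oplus\ch\oplus\cn_+$, the $h_i$ are a basis of $\ch$, and
\begin{equation}\label{trans}
\text{no non-zero element of $\cn_+$ commutes with all the $f_i$.}
\end{equation}
The same holds for $\cn_-$ and the $e_i$. No symmetrisability or integrality is assumed. We need two algebras on which $\cs$ acts by derivations.

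The first is the graded dual $P$ of the coalgebra $U(\cs)/U(\cs)(\ch+\cn_+)$. It is a free supercommutative algebra on $\cn_-^*$, and is $\C[N_-]$ when $\cs$ is semisimple. Only the constants in $P$ are annihilated by all the $f_i$. Let $y_k\in P$ be the elements of degree one with $f_i\la y_k=\delta_{ik}$. They satisfy $h_i\la y_k=a_{ik}y_k$.

For the second, let $L_j$ be the irreducible graded $\cs$-module generated by an even vector $x_j$ with $f_i\la x_j=0$ and $h_i\la x_j=a_{ij}x_j$. Give $L=\bigoplus_{j\in J}L_j$ the diagonal braiding
\begin{equation}\label{blowup}
\Psi(m\tens m')=(-1)^{p(m)p(m')}q_{jj'}\,m'\tens m,\qquad m\in L_j,\ m'\in L_{j'}.
\end{equation}
The space $L$ may be infinite-dimensional. The braiding commutes with $\cs$, so $\cs$ acts on $\B(L)$ by derivations. The coproduct is equivariant, so
\begin{equation}\label{equiv}
[z,\partial_\phi]=\partial_{z\la\phi},\qquad z\in\cs,\ \phi\in L^*,
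\end{equation}
where $L^*$ is the graded dual. We grade everything so that $e_i,y_i,x_j$ have degree one.

\begin{theorem}\label{structure} For every Jordan module $V$ there is an isomorphism of graded algebras
\[ \B(V)\cong\big(P\tens\B(L)\big)\rtimes U(\cn_+)\]
which is the identity on the $e_i,y_i,x_j$.
\end{theorem}
\begin{proof} Put $C=P\tens\B(L)$ and $R=C\rtimes U(\cn_+)$. We verify the hypotheses of Lemma~\ref{recog}. Write $\partial_i,D_i,d_j$ for the operators dual to $e_i,y_i,x_j$. For $v$ of degree $g_b$, equation (\ref{leib}) reads
\begin{equation}\label{need}
\begin{aligned}
\partial_i(vw)&=e_i^*(v)w+q_{bi}\,v\,\partial_iw,\\
D_i(vw)&=y_i^*(v)w+q_{bi}\,v\,(D_iw+a_{ib}\partial_iw),\\
d_j(vw)&=x_j^*(v)w+q_{bj}\,v\,d_jw.
\end{aligned}
\end{equation}
We print the remaining formulae for $p=0$. In general $\partial_i$ and $D_i$ have parity $p(i)$, and one inserts a sign whenever two odd symbols are interchanged. The factors $q_{bi}$ in (\ref{need}) are exactly these signs.

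{\em The operators.} Define $\partial_i,D_i$ on $U(\cn_+)$ by the identity
\begin{equation}\label{defD}
[f_i,u]=D_iu-h_i\,\partial_iu\quad\text{in }U(\cs).
\end{equation}
Such an expression is unique by the PBW theorem. It exists by induction, since expanding $[f_i,e_ku]$ gives
\[ \partial_i(e_ku)=\delta_{ik}u+e_k\partial_iu,\qquad D_i(e_ku)=e_k(D_iu+a_{ik}\partial_iu).\]
For $c\in C$, $u\in U(\cn_+)$ and $\phi\in L^*$, set
\[ \partial_i(cu)=c\,\partial_iu,\qquad D_i(cu)=(f_i\la c)u+c\,D_iu+(h_i\la c)\partial_iu,\qquad d_\phi(cu)=(\partial_\phi c)u,\]
where $\partial_\phi$ acts on the factor $\B(L)$. Let $d_j=d_{x_j^*}$.

The first line of (\ref{need}) is immediate. For $v=y_k$ or $x_{j'}$, the second holds because $f_i,h_i$ are derivations of $C$, and the third holds by (\ref{leib}) in $\B(L)$. For $v=e_k$ we have $e_k\cdot cu=(e_k\la c)u+c\,e_ku$. The third line then follows from (\ref{equiv}), as $e_k\la x_j^*=0$. For the second,
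\begin{align*}
D_i(e_k\cdot cu)-e_k\cdot D_i(cu)
&=\big([f_i,e_k]\la c+\delta_{ik}h_i\la c\big)u+\big([h_i,e_k]\la c\big)\partial_iu+a_{ik}\,c\,e_k\partial_iu\\
&=a_{ik}\,e_k\cdot\partial_i(cu).
\end{align*}

{\em Generation.} The subalgebra generated by $V$ contains $U(\cn_+)$, and its intersection with $C$ is stable under $\cn_+$. So it contains $L$ and $\B(L)$. Let $P_+$ be the augmentation ideal of $P$. The $\cn_+$-module $P_+/P_+^2$ is the graded dual of $\cs/(\ch+\cn_+)$. By the analogue of (\ref{trans}) for $\cn_-$, it is generated by the $y_i$. Hence the subalgebra also contains $P$, and is all of $R$.

{\em The common kernel.} We first show that no non-zero homogeneous $u\in U(\cn_+)$ of positive degree commutes with all the $f_i$. Take a counterexample of least degree. The tensor $\Delta u-u\tens1-1\tens u$ commutes with $f_i\tens1+1\tens f_i$. If it were non-zero, its component of least degree in the first factor would commute with $f_i\tens1$, contrary to minimality. So $u$ is primitive and lies in $\cn_+$, contrary to (\ref{trans}).

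Now let $w\in R$ be homogeneous of positive degree and annihilated by all $\partial_i,D_i,d_j$. Since $\partial_iw=0$, it is also annihilated by the operator $D_i'=f_i\tens\id+\id\tens D_i$ on $C\tens U(\cn_+)$. By (\ref{equiv}), $[D_i',d_\phi]=d_{f_i\la\phi}$. The $L_j$ are irreducible, so the $x_j^*$ generate $L^*$ under $\cn_-$. Hence $d_\phi w=0$ for all $\phi$, which means that $w\in P\tens U(\cn_+)$.

Suppose $w\neq0$. Write $w=\sum_n w_n$ according to the degree in $U(\cn_+)$, and take the least $n$ with $w_n\ne0$. Both $\id\tens\partial_i$ and $\id\tens D_i$ annihilate $w_n$. By (\ref{defD}) and the claim just proved, $n=0$. Since $D_ie_k=0$, the component of $D_i'w$ in $P\tens1$ is $f_i\la w_0$. So $w_0$ is a non-zero constant, although $w$ has positive degree. Thus $w=0$.\end{proof}

\begin{corol}\label{finite} A Jordan module $V$ has polynomial growth if and only if $\cs$ and $L$ are finite-dimensional and the diagonal braiding {\rm(\ref{blowup})} has polynomial growth. In that case
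\[ \GK\B(V)=2\dim(\cn_+)_{\rm even}+\GK\B(L).\]
\end{corol}
\begin{proof} The Hilbert series of $\B(V)$ is the product of those of $P$, $\B(L)$ and $U(\cn_+)$, and the first and third agree. This gives sufficiency and the formula. If $\cn_+$ is infinite-dimensional, it is non-zero in every positive degree, and the growth test applies to $U(\cn_+)$. If some $L_j$ is infinite-dimensional, it too is non-zero in every positive degree. In a Nichols algebra of diagonal type, ordered products of distinct basis vectors are non-zero and have distinct multidegrees. So the growth test applies to $\B(L)$. Finally, $\B(L)$ is a subalgebra of $\B(V)$.\end{proof}

\section{Non-commuting degrees}

In this section $G$ is arbitrary. We write $\ad_xu=xu-(|x|\la u)x$ for homogeneous $x\in V$. The first lemma extends an argument of Rosso \cite{Ro} from the diagonal case.

\begin{lemma}\label{string} Let $V=V_1\oplus V_2$ be a direct sum of crossed modules, and let $x\in V_1$, $y\in V_2$ be homogeneous. If $u_n=\ad_x^ny$ is non-zero for all $n$, then $V$ does not have polynomial growth.
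\end{lemma}
\begin{proof} The algebra $\B(V)$ is bigraded, with $u_n$ of bidegree $(n,1)$. We have
\begin{equation}\label{rec}
\Delta u_{n+1}=(x\tens1+1\tens x)\Delta u_n-(|x|\la\Delta u_n)(x\tens1+1\tens x).
\end{equation}
The two terms $|x|\la u_n\tens x$ cancel, so by induction $\Delta u_n\in u_n\tens1+\B(V_1)\tens\B(V)$. For $n_1<\dots<n_l$, consider the component of $\Delta(u_{n_1}\cdots u_{n_l})$ whose first factor has bidegree $(n,1)$. Each of its terms takes $u_{n_k}\tens1$ from exactly one factor. So the component vanishes for $n<n_1$, and is $u_{n_1}\tens u_{n_2}\cdots u_{n_l}$ for $n=n_1$. By induction on $l$ the products are linearly independent, and the growth test applies.\end{proof}

Let $E_n$ be the component of $\Delta u_n$ in $\B^n(V_1)\tens V_2$. From (\ref{rec}),
\begin{equation}\label{En}
E_0=1\tens y,\qquad E_{n+1}=(x\tens1)E_n-(|x|\la E_n)(x\tens1).
\end{equation}

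We call $q\in\C^\times$ {\em quasi-generic} if $q=1$ or $q$ is not a root of unity, cf.\ \cite{HS}. We call $V$ quasi-generic if, for every $g$, all eigenvalues of $g$ on $V_g$ are quasi-generic. If $0\ne x\in V_g$ and $g\la x=qx$, then $[n;\Psi]!$ acts on $x^{\tens n}$ by the $q$-factorial $[n]_q!$. So $x$ is nilpotent in $\B(V)$ exactly when $q$ is not quasi-generic.

Reduction modulo a prime was used for finite-dimensional Nichols algebras in \cite{HMV}. In the following proof it supplies an infinite sequence of primitive elements.

\begin{theorem}\label{commute} Let $V$ have polynomial growth. If $g$ has a quasi-generic eigenvalue on $V_g$, then $g$ commutes with the whole support of $V$.
\end{theorem}
\begin{proof} We may assume that the support generates $G$. Conjugation permutes this finite set, so there is $m\ge1$ such that all $m$-th powers are central in $G$. Let $0\neq x\in V_g$ with $g\la x=qx$ and $q$ quasi-generic, and let $W$ be the span of $G\la x$. Then $g$ acts on $W_g$ by $q$. Any functional $\xi$ on $W_g$, extended by zero in other degrees, therefore satisfies $(\xi\tens\xi)\Psi=q\,\xi\tens\xi$ on $W\tens W$. So $\xi^{\tens n}\circ[n;\Psi]!=[n]_q!\,\xi^{\tens n}$. As $[n]_q!\ne0$, we obtain an algebra map
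\[ \pi_\xi:\B(W)\to\C[z],\qquad w\mapsto\xi(w)z\quad(w\in W).\]
Suppose that $g$ is not central. There are two cases.

(i) {\em All conjugates of $g$ commute with $g$.} Choose $0\ne y\in V_h$ with $hg\ne gh$. Then $h$ is not conjugate to $g$, so we may take $V_1=W$ and $V_2$ the span of $G\la y$ in Lemma~\ref{string}. By (\ref{En}), the tensor $g\la E_n$ is a sum of terms $b\tens y'$ with $|y'|=g^khg^{-k}$ for some $k$. We have $(b\tens y')(x\tens1)=b(|y'|\la x)\tens y'$, and $|y'|\la x$ has degree different from $g$. Choosing $\xi(x)=1$, we find $(\pi_\xi\tens\id)E_n=z^n\tens y$. So all $u_n$ are non-zero, a contradiction.

(ii) {\em Some conjugate $g'=hgh^{-1}$ does not commute with $g$.} Put $x'=h\la x$, so that $g'\la x'=qx'$. Choose a homogeneous basis of $W$ containing $x$ and $x'$. Let $S\subset\C$ be a finitely generated ring containing $1/m$ and the matrix entries of $G$ in this basis. Then $q$ is a unit of $S$.

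There is a positive integer $n\equiv1$ modulo $m$ for which $1-q^n$ is not a unit of $S$. This is clear if $q=1$. Otherwise it follows from the theorem of Siegel, Mahler and Lang that $u+v=1$ has only finitely many solutions in the units of a finitely generated domain of characteristic zero \cite{La}. Take a maximal ideal containing $1-q^n$, and a valuation ring $\mathcal O\subset\C$ dominating the corresponding local ring. Its residue field $\kappa$ has prime characteristic $\wp$ not dividing $m$, and the order $\ell$ of $q$ in $\kappa$ is prime to $m$.

Let $B_{\mathcal O}\subset\B(W)$ be the $\mathcal O$-subalgebra generated by the basis. Its graded pieces are finitely generated and torsion-free, hence free. So $\bar B=B_{\mathcal O}\tens_{\mathcal O}\kappa$ is a graded bialgebra in crossed $G$-modules with the same Hilbert series as $\B(W)$. If $\xi$ is the coordinate function of $x$, then $\pi_\xi$ maps $B_{\mathcal O}$ onto $\mathcal O[z]$. Hence all powers of $x$ are non-zero in $\bar B$, and likewise all powers of $x'$.

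Fix $r$. By the $q$-binomial formula, the elements
\[ v_a=x^{\ell\wp^a}\quad(1\le a\le r),\qquad v_b'=x'^{\,\ell\wp^b}\quad(r<b\le2r)\]
are primitive in $\bar B$. The degrees $|v_a|$ and $|v_b'|$ do not commute, since the exponents are prime to $m$. The element $z_{ab}=v_av_b'-(|v_a|\la v_b')v_a$ satisfies
\begin{equation}\label{zab}
\Delta z_{ab}=z_{ab}\tens1+1\tens z_{ab}+(\id-\Psi^2)(v_a\tens v_b').
\end{equation}
The last term is non-zero, because $\Psi^2$ changes the $G$-degree of the second factor. So $z_{ab}\ne0$.

For $k\le r$ and an injection $\sigma:\{1,\dots,k\}\to\{r+1,\dots,2r\}$, put $w_\sigma=z_{1\sigma(1)}\cdots z_{k\sigma(k)}$. By (\ref{zab}), the second factor of any term of $\Delta w_\sigma$ has degree $\ell\sum_{s\in X}\wp^s$, for a set $X$ which contains $\sigma(a)$ whenever it contains $a\le k$. The degree determines $X$. So for $b>r$, the component whose second factor has degree $\ell(\wp^k+\wp^b)$ vanishes unless $b=\sigma(k)$. In that case it is
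\[ z_{1\sigma(1)}\cdots z_{k-1,\sigma(k-1)}\tens z_{kb}.\]
By induction on $k$, the $w_\sigma$ are linearly independent. Taking $k=r$ gives $r!$ independent elements of degree at most $2\ell\wp^{2r}$. Polynomial growth would bound their number by an exponential function of $r$, a contradiction.\end{proof}

\section{Classification and examples}

We begin with a consequence of Lemma~\ref{string} which goes back to \cite{Ro}.

\begin{lemma}\label{points} Let $V$ have commuting support and polynomial growth, and let $q_{aa}$ be quasi-generic. For each $b\ne a$ there is an integer $n\ge0$ with $q_{ab}q_{ba}=q_{aa}^{-n}$. If $\dim V_a>1$ then $q_{aa}=1$.
\end{lemma}
\begin{proof} Pass to the sum of the composition factors, and take two of them, $\C x$ from $V_a$ and $\C y$ from $V_b$. Then (\ref{En}) gives $E_n=\prod_{k=0}^{n-1}(1-q_{aa}^kq_{ab}q_{ba})\,x^n\tens y$. This vanishes for some $n$ by Lemma~\ref{string}. If $\dim V_a>1$ we may also take $b=a$, which shows that $q_{aa}$ is a root of unity.\end{proof}

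We use two known results on diagonal braidings.
\begin{itemize}
\item[(D1)] If no label is a root of unity, polynomial growth holds exactly for the twists of the braidings $q_{jj'}=q^{(\alpha_j,\alpha_{j'})}$. Here the $\alpha_j$ are the simple roots of a semisimple Lie algebra $\cg$, and there is one parameter $q$, not a root of unity, for each simple ideal. The Nichols algebra of this braiding is $U_q^+(\cg)$ \cite{Ro,H1,AA}.
\item[(D2)] In general, polynomial growth holds exactly when the root system is finite. This is proved in \cite{AAH2} for rank two and in \cite{AG} for all ranks. The finite root systems are listed in \cite{H2}. For a braiding of Cartan type, finiteness means that the Cartan matrix is of finite type \cite{H1}.
\end{itemize}
The second is needed only for labels which are not quasi-generic.

\begin{theorem}\label{abelian} Let $V$ have commuting support. Assume that no summand of dimension greater than one has a label of multiplicative order $2$ or $3$. Then $V$ has polynomial growth if and only if it is a twist of a Jordan module with $p=0$ such that
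\begin{itemize}
\item[(a)] $A$ is the Cartan matrix of a semisimple Lie algebra $\cs$;
\item[(b)] $a_{ij}$ is a non-positive integer for all $i\in I$, $j\in J$;
\item[(c)] the diagonal braiding obtained by repeating each point $j$ exactly $\dim L_j$ times has a finite root system.
\end{itemize}
\end{theorem}
\begin{proof} The conditions are sufficient by Corollary~\ref{finite} and (D2). Conversely, let $V$ have polynomial growth and let $V_i$ be a summand of dimension greater than one.

Two composition factors of $V_i$ form a diagonal braiding with all entries $q_{ii}$. If $q_{ii}$ has finite order $n\ge4$, this is of Cartan type with off-diagonal entries $2-n\le-2$, which (D2) excludes. So $q_{ii}$ is quasi-generic. By Lemma~\ref{points}, $q_{ii}=1$ and $q_{ib}q_{bi}=1$ for all $b$.

Since $V_i$ is not semisimple, it has a two-dimensional subquotient $W$ on which some $g_b$ is not diagonalisable. Suppose that $g_i$ acts trivially on $W$. Then $b\ne i$. The sum of $W$ and a composition factor of $V_b$ is a twist of a Jordan module with $I=\{i\}$, $J=\{b\}$, $p=0$, $a_{ii}=0$ and $a_{ib}\ne0$. In $L_b$ we have $f_ie_i^n\la x_b=-na_{ib}\,e_i^{n-1}\la x_b$. So $L_b$ is infinite-dimensional, contrary to Corollary~\ref{finite}. Hence $g_i$ is not diagonalisable on $V_i$.

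The braiding of $V_i$ depends only on the operator $g_i$. If $\dim V_i\ge3$, its Jordan form provides a braided subspace of one of two kinds. The first is a block of size $3$, excluded by Corollary~\ref{three}. The second is a block of size $2$ together with a further fixed vector. This is a Jordan module with $a_{ii}=a_{ij}=2$. Here $L_j$ is the $sl_2$-module of lowest weight $2$, which is infinite-dimensional, so this too is excluded. Thus $\dim V_i=2$.

It follows that $V$ is a twist of a Jordan module with $p=0$, and we can rescale the $y_i$ so that $a_{ii}=2$. By Corollary~\ref{finite}, $\cs$ and $L$ are finite-dimensional. The vectors $e_k$ for $k\ne i$, and the $x_j$, are lowest weight vectors for the $i$-th copy of $sl_2$. So $a_{ib}\in\Z_{\le0}$ for all $b\ne i$. If $a_{ik}=0$ then $[e_i,e_k]=0$, and applying $\ad f_k$ gives $a_{ki}=0$. Hence $A$ is a generalised Cartan matrix, of finite type because $\dim\cs<\infty$ \cite[Prop.~4.9]{K1}. Finally, (c) follows from Corollary~\ref{finite} and (D2).\end{proof}

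Let $\cg,q$ be as in (D1), let $\cs$ be a semisimple Lie algebra, and let $M$ be a finite-dimensional $\cs$-module. Any of $\cg,\cs,M$ may be zero. We define a Jordan module $V(\cg,q;\cs,M)$ with $p=0$, with $A$ the Cartan matrix of $\cs$, and with two kinds of points. There is one point for each term in a decomposition of $M$ into irreducibles, and $(a_{ij})_{i\in I}$ is its lowest weight. There is also one point for each simple root of $\cg$; these have $a_{ij}=0$ and braid among themselves as in (D1). All other $q_{ab}$ equal $1$. By Theorem~\ref{structure}, the Nichols algebra of this module is (\ref{list}).

\begin{theorem}\label{main} Let $V$ be a finite-dimensional crossed module over any group. The following are equivalent.
\begin{itemize}
\item[(i)] $\B(V)$ is a domain of finite Gelfand--Kirillov dimension.
\item[(ii)] $V$ is quasi-generic and has polynomial growth.
\item[(iii)] The support of $V$ commutes and $V$ is a twist of some $V(\cg,q;\cs,M)$.
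\end{itemize}
In this case $\B(V)$ is an iterated Ore extension, hence noetherian and Artin--Schelter regular. Writing $\Phi^+$ for the sets of positive roots,
\[ \GK\B(V)=|\Phi^+_\cg|+2|\Phi^+_\cs|+\dim M .\]
\end{theorem}
\begin{proof} A domain has no non-zero nilpotent elements, so (i) implies (ii).

Assume (ii). The support commutes by Theorem~\ref{commute}, and Theorem~\ref{abelian} applies. The diagonal braiding on $L$ has polynomial growth, so we can apply Lemma~\ref{points} to it. A point with label $1$ has $q_{jj'}q_{j'j}=1$ for all $j'$. Let $M$ be the sum of the $L_j$ over these points. If $q_{jj}$ is not a root of unity then $\dim L_j=1$, since two independent vectors in $L_j$ would give $q_{jj}^2=q_{jj}^{-n}$ with $n\ge0$. So these points have $a_{ij}=0$, and (D1) describes their braiding. This proves (iii).

Assume (iii). The algebra $\C[N_-]\tens S(M)$ is a polynomial ring. Adjoining the root vectors of $\cn_+$ in order of decreasing height is a sequence of Ore extensions by derivations. The algebra $U_q^+(\cg)$ is an iterated Ore extension in its root vectors \cite[Ch.~I.6]{BG}. All these generators are multihomogeneous, so any bicharacter twist of (\ref{list}) is again a connected graded iterated Ore extension. This gives (i), and counting generators gives the dimension.\end{proof}

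For a pointed Hopf algebra $H$ with group $G$ of group-like elements, the coradical filtration gives ${\rm gr}\,H=R\rtimes\C G$. The crossed module $R_1$ is the {\em infinitesimal braiding} of $H$ in the sense of \cite{AS1}. The duality argument below follows \cite{AS2}.

\begin{corol} Let $H$ be a pointed Hopf algebra of finite Gelfand--Kirillov dimension such that $V=R_1$ is finite-dimensional and quasi-generic. Then $V$ is a twist of some $V(\cg,q;\cs,M)$. If $M=0$, then $H$ is generated by group-like and skew-primitive elements.
\end{corol}
\begin{proof} We have $\B(V)\subseteq R$ and $\GK R\le\GK{\rm gr}\,H\le\GK H$, so Theorem~\ref{main} applies. Let $M=0$ and suppose that $R_n\ne\B^n(V)$ for some $n$. Each $R_k$ embeds in $V^{\tens k}$ by the coproduct. So $R_1,\dots,R_n$ generate a finitely generated graded braided subgroup, whose growth is polynomial. Its graded dual $R'$ is generated by $V^*$ but is not $\B(V^*)$. The module $V^*$ has polynomial growth, and its summands have the same labels and dimensions as those of $V$. So it is also on our list with $M=0$.

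Choose a non-zero primitive element $z\in R'$ of degree at least $2$ which is $G$-homogeneous and a common eigenvector of the support. Filter $R'$ by word length in $V^*\oplus\C z$. The associated graded bialgebra maps onto $\B(V^*\oplus\C z)$, so $V^*\oplus\C z$ has polynomial growth. The $G$-degree and eigenvalues of $z$ are those of a monomial of some multidegree $\beta\neq0$. Let $A'$ be the Cartan matrix of the algebra $\cs\oplus\cg$ attached to $V^*$. Apply Theorem~\ref{abelian}(b) to $z$ and each block, and Lemma~\ref{points} to each point of $V^*$ and $z$. Together they say that all entries of $A'\beta$ are non-positive. This is impossible for a matrix of finite type and a non-zero vector $\beta\ge0$. Hence $R=\B(V)$, which gives the assertion.\end{proof}

For $\cs=sl_2$ and $M=0$, Theorem~\ref{structure} gives the Jordan plane $ey-ye=-y^2$. With $M$ irreducible it gives the Laistrygonian domains of \cite{AAH1}. Their integer parameter, the `ghost', is the highest weight of $M$. Taking several copies of $sl_2$ gives the Poseidon domains. The first new case is the following.

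\begin{example}\label{sl3} Let $V$ have basis $e_i,y_i$ of degree $g_i$, for $i=1,2$, with
\[ g_k\la y_i=y_i,\qquad g_i\la e_i=e_i+2y_i,\qquad g_k\la e_i=e_i-y_i\quad(k\ne i).\]
It consists of two Jordan blocks with $\Psi^2\ne\id$ between them. Its Nichols algebra is a domain with Hilbert series $(1-t)^{-4}(1-t^2)^{-2}$. Explicitly, it is $\C[y_1,y_2,z]\rtimes U(\cn_+)$, where $\cn_+$ is the Heisenberg Lie algebra generated by
\[ e_1=-y_1^2\frac{\partial}{\partial y_1}+z\frac{\partial}{\partial y_2},\qquad
e_2=(y_1y_2-z)\frac{\partial}{\partial y_1}-y_2^2\frac{\partial}{\partial y_2}-y_2z\frac{\partial}{\partial z}.\]
\end{example}
\begin{proof} This is Theorem~\ref{structure} for $\cs=sl_3$. Put $z=e_1\la y_2$, so that $f_1\la z=y_2$ and $f_2\la z=0$. The other coefficients are checked by applying $f_1$ and $f_2$, whose common kernel in $P$ consists of the constants.

Since the example conflicts with \cite{AAH1}, we give a second proof of polynomial growth. Let $(a_{ik})$ be the Cartan matrix of $sl_3$ and $q=e^s$. Let $V_s$ have basis $x_i^\pm$ of degree $g_i$, with $g_k\la x_i^\pm=q^{\pm a_{ik}}x_i^\pm$. Then $\Psi^2=\id$ between the $x^+$ and the $x^-$. So for generic $s$, the Hilbert series of $\B(V_s)$ is that of $U_q^+(sl_3)\tens U_{q^{-1}}^+(sl_3)$, which is the series stated. In the basis $e_i=(x_i^+-x_i^-)/2s$, $y_i=(x_i^++x_i^-)/2$ we have
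\[ g_k\la e_i=\cosh(sa_{ik})e_i+s^{-1}\sinh(sa_{ik})y_i,\qquad g_k\la y_i=\cosh(sa_{ik})y_i+s\sinh(sa_{ik})e_i .\]
Hence $V_s\to V$ as $s\to0$. The rank of $[n;\Psi]!$ cannot increase in the limit, so $\GK\B(V)\le6$.\end{proof}

\begin{example} Every finite-dimensional contragredient Lie superalgebra, with any choice of simple roots, gives a Nichols algebra of finite Gelfand--Kirillov dimension. For $E_8$ one obtains a domain of dimension $240$ on $16$ generators. For $D(2,1;\alpha)$ one obtains a one-parameter family of dimension $6$ on $6$ generators.
\end{example}
\begin{proof} Apply Corollary~\ref{finite} with $J$ empty. These algebras have $120$ and $3$ positive even roots respectively.\end{proof}

In the same way, $osp(1|2)$ gives the super Jordan plane. An isotropic odd simple root, where $a_{ii}=0$, gives a `pale block' in the language of \cite{AAH1,AAM}.

\section{Concluding remarks}

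Theorem~\ref{main} settles the case of domains, but we have not classified all Nichols algebras of finite Gelfand--Kirillov dimension. Over abelian groups, Theorem~\ref{abelian} omits non-simple summands whose label has order $2$ or $3$. Order $3$ is excluded by the results of \cite{AAH1} in dimensions $2$ and $3$, which we have not reproved. For the label $-1$, Corollary~\ref{finite} gives a criterion when the summand is two-dimensional and all $q_{ib}q_{bi}=1$. Larger summands and other interactions do occur \cite{AAH1,AAM}, and lie outside our theorems. Over non-abelian groups, Theorem~\ref{commute} shows that an element $g$ which does not commute with the support has only non-trivial roots of unity as eigenvalues on $V_g$. What remains there includes the classification of finite-dimensional Nichols algebras.

The bosonisations of the modules $V(\cg,q;\cs,M)$ by $\Z^{I\sqcup J}$ are noetherian pointed Hopf domains. For $\cg=0$ and $M=0$, their algebra structure has the shape of the bicrossproduct \cite{Mabook} associated to the factorisation $\cs=(\cn_-\oplus\ch)\oplus\cn_+$. The next step towards the corresponding pointed Hopf algebras is to determine their liftings. It would also be natural to look for a version of Theorem~\ref{structure} with restricted enveloping algebras, which should give finite-dimensional pointed Hopf algebras of every Dynkin type in positive characteristic.

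\end{document}
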